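\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\Cent}{\mathrm C}
\newcommand{\Norm}{\mathrm N}
\newcommand{\POm}{\mathrm P\Omega}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
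\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\length}{length}

\title{On the isomorphism problem for integral group rings\\
of groups with non-abelian socle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite almost simple group $G$ is determined by its
integral group ring: $\ZZ G\cong\ZZ H$ implies $G\cong H$. We obtain the same
conclusion for every finite group whose socle is a direct power of a
non-abelian simple group $S$, provided $S$ lies outside six families of Lie
type, and for all wreath products $S\wr P$ with no restriction on $S$. The
quotient of $G$ by its socle is recovered from its action on the cohomology
variety of the socle.
\end{abstract}

\section*{Introduction}

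The isomorphism problem, which goes back to Higman's thesis of 1940, asks
whether a finite group $G$ is determined by the ring $\ZZ G$. Hertweck
\cite{He} showed that the answer can be negative, so the question is now for
which groups it is positive. Most of the known classes consist of solvable
groups, see \cite{RS} and the survey \cite[\S3]{MdR}. An important exception
comes from the $F^*$-theorem of Roggenkamp and Scott, which covers the groups
having a normal $p$-subgroup that contains its centralizer (see
\cite[Theorem 1.1]{HK}).

Much less is known when the self-centralizing normal subgroup is a product of
non-abelian simple groups. Kimmerle, Lyons, Sandling and Teague \cite{KLST}
proved that $\ZZ G$ determines the chief factors of $G$, which settles the
case of simple groups. For an almost simple group $S\leq G\leq\Aut(S)$ their
theorem gives $S$, but not the position of $G/S$ inside $\Out(S)$. The complex
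group algebra does not give it either: Bian and Yang \cite{BY} recently found
arbitrarily large families of non-isomorphic almost simple groups with the
same complex group algebra. When the socle is $S^n$ there is a further
difficulty. The quotient $G/S^n$ can be any finite group, for instance one of
Hertweck's, so it cannot be recovered from its own group ring.

We solve the problem for all almost simple groups (Theorem~B), and for groups
with socle $S^n$ for most types of $S$ (Theorem~A). For $N\lhd G$ and a field
$k$, the ring $\ZZ G$ determines the skew group algebra $H^*(N,k)\rtimes G/N$.
We show that this graded algebra determines the group $G/N$, as soon as $G/N$
acts faithfully and with tame ramification on a component of the cohomology
variety of $N$. This is close in spirit to Prill's recovery of a linear group
from its quotient singularity \cite{Pr}. The remaining almost simple groups
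are treated through the action of automorphisms on semisimple classes. There
we identify a class by its eigenvalues in defining characteristic, an idea
used by Bleher \cite{Bl} for the Zassenhaus conjecture in small rank. The
proofs depend on the classification of finite simple groups.

\section{Notation and main results}

Throughout, $S$ is a non-abelian finite simple group. For groups of Lie type
we write $q=p^f$, and we refer to \cite[\S2.5]{GLS} for their automorphisms.
Let $\mathcal E$ be the set of simple groups in the six families
\[
\PSL_{2m+1}(q),\quad \PSU_{2m+1}(q),\quad E_6(q),\quad {}^2E_6(q),\quad
\POm_8^+(q),\quad \Sp_4(2^f).
\]

If $\ZZ G\cong\ZZ H$, we may and do assume that $H$ is a group of units of
augmentation $1$ with $\ZZ G=\ZZ H$. For a subset $T$ of $G$ or $H$, let
$\wh T$ be the sum of its elements. We use the following facts. The first two
are classical (see \cite{Pa} and \cite[Ch.~III]{Se}) and the third is proved
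in \cite{KLST}.
\begin{itemize}
\item[(F1)] $G$ and $H$ have the same class sums. Write $g\approx h$ if the
classes of $g\in G$ and $h\in H$ have the same sum. Then
$|\Cent_G(g)|=|\Cent_H(h)|$, and $g^j\approx h^j$ for all $j\in\ZZ$.
\item[(F2)] The equation $\wh N=\wh M$ defines an isomorphism between the
lattices of normal subgroups $N$ of $G$ and $M$ of $H$. The maps
$\ZZ G\to\ZZ[G/N]$ and $\ZZ H\to\ZZ[H/M]$ then have the same kernel, so that
$\ZZ[G/N]=\ZZ[H/M]$.
\item[(F3)] $G$ and $H$ have isomorphic chief factors, counted with
multiplicity.
\end{itemize}
For a prime $\ell$ we put $k=\overline{\FF}_\ell$. If $g\approx h$ are
$\ell$-regular, they have the same eigenvalues on every $kG$-module. This
follows from (F1) and the surjectivity of the decomposition map.

\begin{theo}\label{ThA}
Let $G$ be a finite group whose socle is isomorphic to $S^n$ for some
$n\geq1$. Assume that $S\notin\mathcal E$, or that $G=S\wr P$ for some
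$P\leq\Sym(n)$. If $\ZZ G\cong\ZZ H$, then $G\cong H$.
\end{theo}

For $n=1$ the six families can be handled by a separate argument.

\begin{theo}\label{ThB}
Let $G$ be any finite almost simple group. If $\ZZ G\cong\ZZ H$, then
$G\cong H$.
\end{theo}

In both theorems, let $N\cong S^n$ be the socle of $G$. By (F2) it corresponds
to the socle $M$ of $H$. Applying (F3) to $G$ and to $G/N$ gives
$M\cong S^n$. So $G$ and $H$ both lie between $S^n$ and
$\Aut(S)\wr\Sym(n)$, and it suffices to prove that
\[
Q:=G/N\quad\text{and}\quad Q':=H/M\quad\text{are conjugate in }
\Out(S)\wr\Sym(n).
\]
A consequence for primitive permutation groups is given in the last section.

\section{Cohomology varieties and quotient groups}

In this section $N\lhd G$ and $M\lhd H$ are any corresponding normal
subgroups, with quotients $Q$ and $Q'$.

Let $V_N$ be the variety of $k$-algebra homomorphisms $H^*(N,k)\to k$. It is a
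\emph{cone}, meaning that its coordinate ring is non-negatively graded with
$k$ in degree $0$. We recall Quillen's stratification \cite{Qu},
\cite[\S5.6]{Be}. Let $E\leq N$ be an elementary abelian $\ell$-subgroup. Then
$V_E=k\otimes E$, and restriction gives a finite map $V_E\to V_N$, whose image
we call $X_E$. The irreducible components of $V_N$ are the $X_E$ with $E$
maximal. Let $V_E^+$ be the complement in $V_E$ of all $V_{E_0}$ with $E_0<E$.
Then $V_N$ is the disjoint union of the images of the $V_E^+$, for $E$ up to
conjugacy, and the map from $V_E^+/\Norm_N(E)$ to its image is an inseparable
isogeny.

View $kQ=kQ'$ as a right $kG$-module and put $A:=\Ext^*_{kG}(kQ,kQ)$. By
Shapiro's lemma this graded algebra is a skew group algebra in two ways:
\[
A=R\rtimes Q=R'\rtimes Q',\qquad R:=H^*(N,k),\quad R':=H^*(M,k).
\]
Its part of degree $0$ is $kQ=kQ'$, and the two groups define the same
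augmentation on it.

Let $v$ be a point of $V_N$ with values in a domain $B\supseteq k$. We write
$Y_v$ for the left $A$-module $BQ$ on which $Q$ acts by left multiplication
and $R$ acts by
\[
r\cdot g=r(gv)\,g\qquad(r\in R,\ g\in Q).
\]
It is the module induced from the character $v$ of $R$. Right multiplication
by $g$ is an isomorphism $Y_{gv}\to Y_v$. Over a field, $Y_v$ is therefore
absolutely simple if and only if $v$ has trivial stabilizer in $Q$. We define
$Y'_{v'}$ in the same way for points $v'$ of $V_M$.

\begin{prop}\label{recover}
Let $X$ be a $Q$-stable irreducible component of $V_N$ on which $Q$ acts
faithfully. Assume that the pointwise stabilizer in $Q$ of every irreducible
hypersurface of $X$ is an abelian $\ell'$-group. Then there are a group
isomorphism $\iota\colon Q\to Q'$, an irreducible component $X'$ of $V_M$ and
an isomorphism of cones $\theta\colon X\to X'$ such that
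\[
\theta(gx)=\iota(g)\theta(x)\quad\text{and}\quad Y'_{\theta(x)}\cong Y_x
\qquad\text{for all }g\in Q,\ x\in X.
\]
\end{prop}

\begin{proof}
\emph{Step 1: a generic eigenvector.} Let $K=k(X)$ and let $v\in X(K)$ be the
generic point. Then $Y_v$ is absolutely simple. The algebra $R'$ is
commutative modulo a nilpotent ideal. So, over a finite extension $K_1$ of
$K$, it has a common eigenvector $u\in Y_v=K_1Q$, of some weight
$v'\in V_M(K_1)$. The map $Y'_{v'}\to Y_v$, $y\mapsto yu$, is a non-zero
homomorphism, hence an isomorphism. Thus $u$ is a unit of $K_1Q$, and we scale
it to have augmentation $1$. Moreover $v'$ has trivial stabilizer, so the
common eigenvectors of $R'$ of augmentation $1$ are exactly the $g'u$ with
$g'\in Q'$.

Let $B$ be the integral closure of $k[X]$ in $K_1$. Since $R'$ acts on $Y_v$
by matrices over $k[X]$, we have $v'\in V_M(B)$.

\emph{Step 2: $u$ lies in $BQ$.} Let $\cO$ be the completion of $B$ at a prime
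of height one, with uniformizer $\varpi$ and residue field $\mathbb K$. As $B$
is normal, it suffices to show that $u\in\cO Q$. Put $Y=\cO Q$ and
$Y'=\cO Qu$, and let $\Lambda$ be the image of $\cO\otimes A$ in
$\End_\cO(Y)$. Then $Y$ and $Y'$ are $\Lambda$-lattices in the same vector
space, isomorphic to $Y_v$ and $Y'_{v'}$ formed over $\cO$.

The reduction $\bar v$ of $v$ is a generic point of a hypersurface, so its
stabilizer $I$ is an abelian $\ell'$-group. For $\lambda\in\Hom(I,k^\times)$
let $z_\lambda\in kI$ be the associated idempotent. Then $Y/\varpi Y$ is the
direct sum of the modules $L_\lambda=\mathbb KQz_\lambda$. These are simple
and pairwise non-isomorphic, since their weight spaces are lines permuted
transitively by $Q$, and $I$ acts by $\lambda$ on the line of weight $\bar v$.

Let $\bar R$ be the image of $\cO\otimes R$ in $\Lambda$. Since $\cO$ is
complete, $\bar R$ contains the coordinate projection $e\colon\cO Q\to\cO I$.
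Then $e_\lambda=z_\lambda e$ is an idempotent of rank one with image
$\cO z_\lambda$. It is a primitive idempotent of $\Lambda$ belonging to
$L_\lambda$. So the lattices
\[
Y(\lambda):=\Lambda e_\lambda Y,\qquad Y'(\lambda):=\Lambda e_\lambda Y'
\]
depend only on $Y$, $Y'$ and the simple module $L_\lambda$. As $e_\lambda$ has
rank one, $Y'(\lambda)=\varpi^{a_\lambda}Y(\lambda)$ for some
$a_\lambda\in\ZZ$.

We have $Y(\lambda)=\bigoplus_{g\in Q/I}g\bar Rz_\lambda$. The diagonal
automorphism $g\mapsto\lambda(g)^{-1}g$ of $\cO I$ commutes with $\bar R$ and
sends $z_1$ to $z_\lambda$. Hence
\[
Y=\sum_\lambda Y(\lambda),\quad\text{and }\length(Y/Y(\lambda))
\text{ does not depend on }\lambda. \tag{$*$}
\]
By the Brauer--Nesbitt principle, $Y'/\varpi Y'$ has the same composition
factors as $Y/\varpi Y$, so none is repeated. It is induced from the regular
module of the stabilizer $I'$ of $\bar v'$. So that regular module has no
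repeated composition factor, and $I'$ is an abelian $\ell'$-group as well.
Using $A=R'\rtimes Q'$ we now get $(*)$ for $Y'$. The difference
\[
\length(Y'/Y'(\lambda))-\length(Y/Y(\lambda))-|Q|a_\lambda
\]
is the relative index of $Y'$ and $Y$. Hence $a_\lambda=a$ is independent of
$\lambda$, and $\cO Qu=\varpi^a\cO Q$. Applying the augmentation gives $a=0$.

\emph{Step 3: $u$ lies in $kQ$.} Let $c$ be a coefficient of $u$. By Step 2,
its minimal polynomial over $K$ has coefficients in the normalization of
$k[X]$, a graded ring with $k$ in degree $0$. Each $t\in k^\times$ acts on $K$
through the grading. Extend this automorphism to an algebraic closure of $K$.
It multiplies the matrix of an element of $R'$ of degree $i$ by $t^i$, so it
permutes the finitely many vectors $g'u$. The minimal polynomial of $c$ thus
has a finite orbit under $k^\times$. Its coefficients therefore have degree
$0$, and $c\in k$.

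\emph{Step 4: definition of $\theta$ and $\iota$.} By Step 3, the equation
$r'u=r'(v')u$ shows that $r'\mapsto r'(v')$ is a graded homomorphism
$R'\to k[X]$. Let $\theta\colon X\to V_M$ be the corresponding morphism. Right
multiplication by $u$ is an isomorphism $Y'_{\theta(x)}\to Y_x$ for all
$x\in X$. The vector $u^{-1}\in Y'_{v'}$ has weight $v$ for $R$, and $R$ acts
on $Y'_{v'}$ by matrices over the image of $R'$. So $R'\to k[X]$ is onto and
$\theta$ is a closed embedding.

For $g\in Q$, the vector $ug\in Y_v$ is an eigenvector of $R'$ of weight
$\theta(gv)$. By Step 1, $ug=\iota(g)u$ for some $\iota(g)\in Q'$, and
$\theta(gv)=\iota(g)\theta(v)$. The map $\iota\colon g\mapsto ugu^{-1}$ is an
isomorphism from $Q$ to $Q'$.

It remains to see that $\theta(X)$ is a component. Let $X'$ be a component
containing it. The generic point of $X'$ has trivial stabilizer, so Step 1
applies with $G$ and $H$ exchanged. It gives an irreducible variety $\wt X$, a
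finite surjection $\pi\colon\wt X\to X'$ and a morphism
$\eta\colon\wt X\to V_N$ with $\Hom_A(Y_{\eta(y)},Y'_{\pi(y)})\neq0$
generically, hence for all $y$. Some $Q'$-conjugate of $\pi(y)$ is then a
weight of $R'$ on $Y_{\eta(y)}$, so $\eta$ has finite fibres. Also
$\pi(y)=\theta(x)$ implies $\eta(y)\in Qx$. So the closure of $\eta(\wt X)$
contains $X$, hence equals $X$. This gives $\dim X'=\dim X$ and
$X'=\theta(X)$.
\end{proof}

\section{Simple factors and their automorphisms}

We return to the socles $N=S_1\times\dots\times S_n$ and
$M=S'_1\times\dots\times S'_n$, all factors being identified with $S$. By the
K\"unneth formula, $V_N$ and $V_M$ are both $V_S^n$. We first show that the
isomorphism of Proposition~\ref{recover} respects the factors.

\begin{lem}\label{weight}
We have $\sum_i\wh{S_i}=\sum_i\wh{S'_i}$ in $\ZZ G$.
\end{lem}

\begin{proof}
By (F1) and (F2), the sum of the elements of $M$ with exactly $j$ non-trivial
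coordinates equals $\wh{T_j}$ for a normal, inverse-closed subset $T_j$ of
$N$. The $T_j$ partition $N$, and their sums multiply like the distance
matrices of the Hamming graph $H(n,|S|)$. So the Cayley graph of $N$ with
respect to $T:=T_1$ is distance-regular with the parameters of $H(n,|S|)$. As
$|S|\neq4$, it is isomorphic to $H(n,|S|)$ by Egawa's theorem \cite{Eg}. Hence
$T$ is a union of $n$ disjoint cliques with no edges between them.

Let $a,b\in T$ with $ab\neq ba$. Then $ab=b\cdot b^{-1}ab=aba^{-1}\cdot a$ has
three distinct factorizations in $T$, whereas an element of $T_2$ has only
two. So $ab\in T$. It follows that elements of different cliques commute.
Conjugation by an element of $T$ therefore stabilizes every clique. As $T$
generates $N$, the cliques generate $n$ pairwise commuting non-trivial normal
subgroups of $N$, and these must be the $S_i$. Thus
$T\subseteq\bigcup_i(S_i\setminus\{1\})$, and both sets have $n(|S|-1)$
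elements.
\end{proof}

Let $Q_i$ be the stabilizer in $Q$ of the index $i$, and let
$\rho_i\colon Q_i\to\Out(S)$ be given by the action on $S_i$. Define $Q'_i$
and $\rho'_i$ likewise.

\begin{lem}\label{axes}
Assume that Proposition~\ref{recover} applies, and write $X=\prod X_i$ and
$X'=\prod X'_i$ with components $X_i,X'_i\neq\{0\}$ of $V_S$. After
renumbering the factors of $M$, the isomorphism $\iota$ is compatible with the
actions on $\{1,\dots,n\}$, and $\theta$ restricts to isomorphisms of cones
$X_i\to X'_i$ intertwining $\rho_i$ and $\rho'_i\iota$.

If moreover $\rho_i$ and $\rho'_i\iota$ are conjugate under $\Out(S)$ for
every $i$, then $G\cong H$.
\end{lem}

\begin{proof}
Let $\mathfrak a_i$ be the augmentation ideal of $\ZZ S_i$. The annihilator of
$\sum_i\wh{S_i}$ in $\ZZ G$ is $\mathfrak a_1\cdots\mathfrak a_n\ZZ G$. Let $U$
be its tensor product with $k$. By Lemma~\ref{weight}, the same module is
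obtained from $H$. So is the ideal $\mathcal I$ of $A$ spanned by the Yoneda
products of $\Ext^*_{kG}(U,kQ)$ with $\Ext^*_{kG}(kQ,U)$.

Let $\mathfrak a$ be the augmentation ideal of $kS$. The Yoneda products of
$\Ext^*_{kS}(\mathfrak a,k)$ with $\Ext^*_{kS}(k,\mathfrak a)$ span
$H^{>0}(S,k)$, by dimension shifting and because
$\Hom_{kS}(\mathfrak a,k)=H^1(S,k)=0$. As $U$ is induced from the $kN$-module
$\mathfrak a^{\otimes n}$, Shapiro's lemma and the K\"unneth formula give
\[
\mathcal I=H^{>0}(S,k)^{\otimes n}\cdot kQ .
\]
So $\mathcal I$ annihilates $Y_x$ exactly when some coordinate $x_i$ is zero,
and similarly for $Y'_{x'}$. Hence $\theta$ maps $\bigcup_i\{x_i=0\}$ onto
$\bigcup_i\{x'_i=0\}$. It matches the $n$ irreducible components of these
sets, equivariantly for $\iota$. The intersection of all components but the
$i$-th is the axis $X_i$, on which $Q_i$ acts through $\rho_i$. This proves
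the first assertion.

Finally, consider homomorphisms $Q\to\Out(S)\wr\Sym(n)$ lifting a given
permutation action. By the non-abelian Shapiro lemma, they are determined up
to $\Out(S)^n$-conjugacy by the conjugacy classes of the maps
$Q_i\to\Out(S)$. This gives the second assertion.
\end{proof}

We now choose the prime and the component. For an elementary abelian
$\ell$-subgroup $E$ of $S$, let $W\leq\wt W\leq\GL(E)$ be the groups induced
by $\Norm_S(E)$ and $\Norm_{\Aut(S)}(E)$. A \emph{pseudo-reflection} is a
non-trivial linear map fixing a hyperplane pointwise. We call $E$
\emph{adapted} if it is a maximal elementary abelian $\ell$-subgroup and
\begin{itemize}
\item[(i)] $\Aut(S)=S\,\Norm_{\Aut(S)}(E)$ and $\Cent_{\Aut(S)}(E)\leq S$, so
that $\wt W/W\cong\Out(S)$;
\item[(ii)] for each subgroup $E_0$ of index $\ell$ in $E$, the image of
$\Cent_{\Aut(S)}(E_0)$ in $\Out(S)$ is an abelian $\ell'$-group.
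\end{itemize}

\begin{prop}\label{adapted}
If $S\notin\mathcal E$, then $S$ has an adapted subgroup $E\neq1$ of one of the
following kinds.
\begin{itemize}
\item[(a)] $\ell$ is odd and $|\Out(S)|\leq2$.
\item[(b)] $\ell$ is odd and the Sylow $\ell$-subgroups of $S$ are cyclic.
\item[(c)] $S$ is of Lie type, $\ell=p<|E|$, and $E$ is, up to conjugacy, the
only abelian unipotent radical of its order of a parabolic subgroup. Moreover
$W$ contains no pseudo-reflection and $\Norm_{\GL(E)}(W)=\wt W$.
\end{itemize}
\end{prop}

\begin{proof}
In cases (a) and (b), condition (ii) follows from (i). For (b), note that
$\Out(S)$ is then a section of $\FF_\ell^\times$.

\emph{Alternating and sporadic groups.} For $\Alt(m)$ with $m\neq6$, take an
odd prime $\ell$ dividing $m(m-1)$, and let $E$ be generated by
$\lfloor m/\ell\rfloor$ disjoint $\ell$-cycles. It is self-centralizing in
$\Sym(m)$ and is normalized by an $(\ell-1)$-cycle. This gives (a).

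If $S$ is sporadic with $\Out(S)=1$, any odd prime divisor of $|S|$ will do.
For $J_2$ take $E=5^2$. For the other sporadic groups and the Tits group take
a Sylow subgroup, of the following prime order:
\[
\begin{array}{cccccccccccc}
M_{12}&M_{22}&HS&J_3&McL&He&Suz&O'N&Fi_{22}&HN&Fi_{24}'&{}^2F_4(2)'\\
11&11&11&19&7&17&13&31&13&19&29&13
\end{array}
\]
In each case the outer automorphism moves a class meeting $E$ \cite{At}, which
gives (i).

\emph{Orthogonal groups over $\FF_2$.} Take $E$ of order $\ell$, where $2$ has
order $2m$ modulo $\ell$ for $\Omega_{2m}^-(2)$, $m\geq4$, and order $m$ for
$\Omega_{2m}^+(2)$, $m\geq5$ odd. The Sylow subgroup is cyclic and the
centralizer of $E$ in the full orthogonal group has odd order $2^m\pm1$. For
$\Omega^+_{2m}(2)$ with $m\geq6$ even, take $E=3^m\leq\mathrm O_2^-(2)^m$,
which is self-centralizing and normalized by a transvection. These give (a).

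\emph{Groups with cyclic $\Out(S)$ and no diagonal automorphisms.} By
Zsigmondy's theorem, choose $\ell$ such that $p$ has the following order
modulo $\ell$:
\[
\begin{array}{cccccc}
\Sp_{2m}(2^f),\ m\geq3&E_7(2^f)&E_8(q)&F_4,\ {}^2F_4,\ {}^3D_4&G_2,\ {}^2G_2&{}^2B_2\\
2mf&18f&30f&12f&6f&4f
\end{array}
\]
Here Suzuki and Ree groups have $q=p^f$ with $f$ odd. We make three changes.
For $\Sp_6(2)$, which has no outer automorphism, take $\ell=7$. For odd $f$,
take order $8f$ for $F_4(2^f)$ and order $3f$ for $G_2(3^f)$. The Sylow
$\ell$-subgroups are cyclic. Let $E=\langle x\rangle$ have order $\ell$.

Suppose that $S\neq{}^3D_4(q)$ and that a subgroup of prime order $r$ of
$\Out(S)$ fixes the class of $x$. Write $S=\bG^F$. That subgroup is generated
by a Steinberg endomorphism $F_0$ with $F_0^r=F$. By Lang's theorem the
$\bG$-class of $x$ meets $\bG^{F_0}$. But $\bG^{F_0}$ is a subfield subgroup,
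or is ${}^2F_4(q)$ or ${}^2G_2(q)$ in the last two modified cases, and its
order is prime to $\ell$. This is a contradiction. For ${}^3D_4(q)$, the group
$\Out(S)$ has order $3f$ and is generated by an automorphism sending $x$ to a
conjugate of $x^p$, while $|W|=4$. So (b) holds in all cases.

\emph{The other groups.} Here $\ell=p$ and $E$ is the following unipotent
radical, given as a module for $W_0:=O^{p'}(W)$:
\[
\begin{array}{lll}
S&W_0\text{ (up to centre)}&E\\ \hline
\PSL_2(q),\ q\geq5&1&\FF_q\\
\PSL_{2m}(q),\ m\geq3&\SL_m(q)\times\SL_m(q)&m\times m\text{ matrices}\\
\PSU_{2m}(q),\ m\geq3&\SL_m(q^2)&\text{Hermitian matrices}\\
\POm^\pm_{2m}(q)\neq\POm_8^+(q),\ m\geq3,\ q>2&\Omega^\pm_{2m-2}(q)&\text{natural module}\\
\Omega_{2m+1}(q),\ m\geq2,\ q\text{ odd}&\Omega_{2m-1}(q)&\text{natural module}\\
\PSp_{2m}(q),\ m\geq3,\ q\text{ odd}&\SL_m(q)&\text{symmetric matrices}\\
E_7(q),\ q\text{ odd}&E_6(q)&\FF_q^{27}
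\end{array}
\]
Up to the usual isomorphisms in small rank, this completes the list of groups
outside $\mathcal E$. In each line, no other class of parabolic subgroups has
an abelian radical of order $|E|$. Indeed other abelian radicals occur only
for $\PSL_{2m}(q)$ and $\POm^+_{2m}(q)$, with orders $q^{a(2m-a)}$
($a\neq m$) and $q^{m(m-1)/2}$. Also $\Cent_{\Aut(S)}(E)=E$ (see
\cite[\S\S2.6, 3.1]{GLS}). So $E$ is maximal and (i) holds. If $f=1$ in the
first line or in one of the last three, then $|\Out(S)|=2$ and we have (a). We
verify (ii) and (c) in the remaining cases.

We first compute the normalizer. For $\PSL_2(q)$, the group $W$ consists of
the squares of $\FF_q^\times$, and its normalizer is
$\Gamma\mathrm L_1(q)=\wt W$. In the other lines $\End_{W_0}(E)=\FF_q$, so an
element of the normalizer is semilinear. After multiplying by a field
automorphism we may assume it is linear. In the orthogonal cases it is then a
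similarity, and every similarity of $E$ lies in $\wt W$. In the other cases it
induces an automorphism of $W_0$ stabilizing the $\FF_q$-module $E$. By
Steinberg's theorems on automorphisms and on simple modules
\cite[\S\S2.5, 2.8]{GLS}, this is an inner-diagonal automorphism, possibly
composed with the one induced by transposition of matrices in the second and
third lines. All of these are induced by $\wt W$, which also contains the
scalars $\FF_q^\times$. So $\Norm_{\GL(E)}(W)=\wt W$.

Next we claim that a pseudo-reflection of the $\FF_p$-space $E$ lying in
$\wt W$ has order prime to $p$ and is not in $W$. Let $f\geq2$. An
$\FF_q$-linear map is then not a pseudo-reflection, and a non-linear
semilinear map fixes at most $|E|^{1/2}$ vectors. This leaves only non-linear
maps for $\PSL_2(p^2)$ with $p$ odd, where $\wt W$ is a $p'$-group. Let $f=1$.
In the fourth line $p$ is odd and a pseudo-reflection is an orthogonal
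reflection, whereas $W$ consists of proper similarities. In the second and
third lines, the elements of $\wt W$ have the form $x\mapsto axb$ or
$x\mapsto a\,{}^t\!x\,b$ over $k$. A pseudo-reflection would fix pointwise a
hyperplane section of the variety $\PP^{m-1}\times\PP^{m-1}$ of matrices of
rank one. That section maps onto both factors and has dimension $2m-3>m-1$,
which excludes both forms. The claim follows.

Finally, if $E^g\neq E$ then $|E:E\cap E^g|\geq p^2$. Indeed this index is a
power of $q$ by the Bruhat decomposition. When $f=1$, the intersection has
order at most $q^{(m-1)^2}$ in the second and third lines, and at most $q$ in
the fourth. So an automorphism centralizing a subgroup $E_0$ of index $p$
normalizes $E$. The group $\Cent_{\Aut(S)}(E_0)/E\leq\wt W$ fixes a hyperplane
and contains no transvection. It is thus a cyclic $p'$-group, which gives
(ii).
\end{proof}

In case (c), the action on the component $X_E$ is enough to identify outer
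automorphisms.

\begin{lem}\label{local}
Let $E$ be adapted of kind {\rm(c)}. Let $\rho,\rho'\colon\Delta\to\Out(S)$ be
homomorphisms from a finite group. Let $\theta$ be an isomorphism of cones
from $X_E$ to a component of $V_S$, intertwining $\rho$ and $\rho'$. Then
$\rho$ and $\rho'$ are conjugate under $\Out(S)$.
\end{lem}

\begin{proof}
Write $\theta(X_E)=X_{E'}$, so that $|E'|=|E|$, and put
$W'=\Norm_S(E')/\Cent_S(E')$. Through $\theta$, the polynomial rings
$\cP=k[V_E]$ and $\cP'=k[V_{E'}]$ are both finite graded extensions of
$k[X_E]$. By Quillen's theorem, the perfect closures of their fraction fields
are Galois over the perfect closure of $k(X_E)$, with groups $W$ and $W'$. In
particular $\cP^W$ is a graded subring of the polynomial ring
$\cP'':=(\cP')^{1/p^a}$ for large $a$.

Let $B$ be the normalization of the quotient of $\cP\otimes_{\cP^W}\cP''$ by a
minimal prime of maximal dimension. It is a graded domain, finite over $\cP$
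and over $\cP''$. Its fraction field is Galois over that of $\cP''$, with a
group $\Gamma\leq W$ that preserves the grading. An element in the inertia
group of a height one prime of $B$ fixes a hypersurface of $V_E$ pointwise. It
is trivial, since $W$ has no pseudo-reflection. By purity of the branch locus
\cite[X.3.1]{SGA}, $B$ is \'etale over $\cP''$, so $\Gamma$ acts freely. As
$\Gamma$ fixes the vertex of the cone, $\Gamma=1$. We obtain a graded
inclusion $\cP\subseteq\cP''$, and hence a surjection $W'\to W$.

Now $|\Norm_S(E')|_p\geq|E'|\,|W'|_p\geq|E|\,|W|_p=|S|_p$, so equality holds
throughout. Thus $E'$ is a Sylow subgroup of $\Cent_S(E')$ and the kernel of
$W'\to W$ is a $p'$-group. Since $O_p(W)=1$, we get
$O_p(\Norm_S(E'))=E'$. By the Borel--Tits theorem \cite[\S3.1]{GLS}, $E'$ is
the unipotent radical of a parabolic subgroup. So we may take $E'=E$.

The two Galois extensions then have the same degree. So $\theta$ lifts to a
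graded automorphism of the perfect closure of $\cP$. It induces a
homeomorphism $\wt\theta$ of $V_E$ commuting with scalars. Put
\[
\wt\Delta=\{(w,\delta)\in\wt W\times\Delta\mid wW=\rho(\delta)\}.
\]
For $(w,\delta)\in\wt\Delta$, the map $w'=\wt\theta w\wt\theta^{-1}$ lifts
$\rho'(\delta)$. By Galois theory it lies in $\wt W$, with
$w'W=\rho'(\delta)$. So $w$ and $w'$ define two representations of
$\wt\Delta$ on $E$. Both map $W\times1$ onto $W$, so both are irreducible over
$\FF_p$. The homeomorphism $\wt\theta$ sends each eigenspace of $w$ onto the
eigenspace of $w'$ for the same eigenvalue. Hence the two representations have
the same Brauer character, and they are isomorphic over $\FF_p$. An
intertwining matrix normalizes $W$, so lies in $\wt W$. Its image in $\Out(S)$
conjugates $\rho$ to $\rho'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThA}]
Assume first that $S\notin\mathcal E$. Take $E$ as in
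Proposition~\ref{adapted} and put $X=X_E^n$. By Quillen's stratification, the
stabilizer in $\Out(S)$ of a point coming from $V_{E_0}^+$ is the image of
$\Cent_{\Aut(S)}(E_0)$. So (i) and (ii) say that $\Out(S)$ acts faithfully on
$X_E$, and that pointwise stabilizers of irreducible hypersurfaces are abelian
$\ell'$-groups. In particular $Q$ acts faithfully on $X$.

Let $I\leq Q$ fix an irreducible hypersurface of $X$ pointwise. If
$\dim X_E\geq2$, a non-trivial element of $I$ moves no index and acts
non-trivially on exactly one factor. The hypersurface is then pulled back from
that factor, and $I$ is an abelian $\ell'$-group by the above. If
$\dim X_E=1$, then $\ell$ is odd, the Sylow subgroups of $S$ are cyclic, and
the even cohomology of $S$ is a polynomial ring in one variable. So $Q$ acts
on $X=k^n$ by monomial matrices. A monomial pseudo-reflection is diagonal or
has order $2$, so $I$ is a cyclic $\ell'$-group.

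Thus Proposition~\ref{recover} applies. By Lemma~\ref{axes}, we have to show
that $\rho_i$ and $\rho'_i\iota$ are conjugate. In case (c) this is
Lemma~\ref{local}. In case (b), $\Out(S)$ acts on the line $V_S$ by a faithful
character, so $\rho_i=\rho'_i\iota$. In case (a), faithfulness on $X_E$ gives
$\ker(\rho'_i\iota)\leq\ker\rho_i$. So there are at least as many non-trivial
$\rho'_i$ as non-trivial $\rho_i$. Exchanging $G$ and $H$ shows that these
numbers are equal. Since $|\Out(S)|\leq2$, we get $\rho_i=\rho'_i\iota$ for
all $i$.

Now let $G=S\wr P$ with $S$ arbitrary, so that all $\rho_i$ are trivial. Let
$E$ be an elementary abelian $2$-subgroup of $S$ of maximal rank. This rank is
at least $2$, so no non-trivial element of $P$ fixes a hypersurface of
$X_E^n$. Proposition~\ref{recover} and Lemma~\ref{axes} apply. In particular
$Q$ and $Q'$ have the same number of orbits on the factors. By
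Lemma~\ref{weight} and (F1), the number of $G$-classes in $\bigcup S_i$ equals
the number of $H$-classes in $\bigcup S'_i$. Hence each $\rho'_i(Q'_i)$ fixes
every conjugacy class of $S$. An automorphism of $S$ with this property is
inner \cite[Theorem C]{FS}. So all $\rho'_i$ are trivial, and $G\cong H$.
\end{proof}

\section{Proof of Theorem B and a corollary}

Now $n=1$, and we must show that $Q$ and $Q'$ are conjugate in $\Out(S)$. By
Theorem~\ref{ThA} we may assume that $S\in\mathcal E$. There is nothing to
prove if $\Out(S)$ is cyclic, since $|Q|=|Q'|$. This disposes of $\Sp_4(2^f)$
and $\PSL_3(8)$.

Write $S=O^{p'}(\bG^F)$ with $\bG$ adjoint, and let $Z$ be the centre of the
simply connected cover of $\bG$. Then $\Out(S)=D\rtimes\Phi$, where
$D=\bG^F/S\cong Z/[Z,F]$, and $\Phi$ is generated by the graph automorphisms
and by the field automorphism $\phi$ coming from $t\mapsto t^p$. We apply (F1)
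also to $\ZZ Q=\ZZ Q'$. If $g\approx h$, then their images satisfy
$x\approx x'$.

We need a form of Shintani descent that keeps track of diagonal automorphisms.
Let $F_0$ be a product of a graph automorphism and a power of $\phi$ with
$F_0^m=F$, and let $\psi\in\Phi$ be its image, of order $m$. For
$x=\delta\psi$ with $\delta\in D$, let $\kappa(x)$ be the image of $\delta$ in
$D/[D,\psi]=Z/[Z,F_0]$. It determines $x$ up to $D$-conjugacy. Denoting lifts
to the simply connected cover by a tilde, we also have the surjective
homomorphism
\[
\kappa_0\colon\bG^{F_0}\to Z/[Z,F_0],\qquad s\mapsto\tilde s^{-1}F_0(\tilde s).
\]
It commutes with the elements of $\Phi$ that centralize $F_0$. We use it to
follow rational semisimple classes under automorphisms, as Cabanes and
Sp\"ath do in \cite[\S3]{CS}.

\begin{lem}\label{shintani}
Let $x\in D\psi$, viewed as a coset of $S$ in $\Aut(S)$. Up to
$\bG$-conjugacy, the $m$-th powers of the elements of $x$ are exactly the
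$s\in\bG^{F_0}$ with $\kappa_0(s)=\kappa(x)$. In particular $x$ contains an
element of order $m$ if and only if $\kappa(x)=1$. Such an element is
$\bG^F$-conjugate to $\psi$.
\end{lem}

\begin{proof}
By Lang's theorem, an element of $\bG^F\psi$ has the form $g=y\psi$ with
$y=aF_0(a)^{-1}$ and $a\in\bG$. The condition $y\in\bG^F$ is equivalent to
$s:=F(a)^{-1}a\in\bG^{F_0}$, and every $s\in\bG^{F_0}$ arises in this way. We
have $g^m=aF(a)^{-1}=asa^{-1}$. With the lifts determined by a lift
$\tilde a$,
\[
\tilde y^{-1}F(\tilde y)
=F_0(\tilde a)\,\tilde s^{-1}F_0(\tilde s)\,F_0(\tilde a)^{-1}
=\tilde s^{-1}F_0(\tilde s).
\]
So $\kappa(gS)=\kappa_0(s)$. Cosets with the same value of $\kappa$ are
conjugate under $\bG^F$, and $s=1$ means that $a\in\bG^F$.
\end{proof}

Field and graph automorphisms are detected in cohomology. The $kQ$-module
$H^i(S,k)=\Ext^i_{kG}(kQ,k)$ is the same whether it is formed from $G$ or from
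$H$. Let $\ell\nmid2p|Z|$ be such that $S$ has a non-trivial cyclic Sylow
$\ell$-subgroup. Let $z\in S$ have order $\ell$ and put
$e=|\Norm_S(\langle z\rangle):\Cent_S(z)|$. Define
$\chi_\ell\colon\Out(S)\to\FF_\ell^\times$ by $\chi_\ell(a)=j^e$ when $a(z)$
is $S$-conjugate to $z^j$. Up to inversion, this is the character of $\Out(S)$
on the line $H^{2e}(S,k)$. Hence
\[
x\approx x'\quad\Longrightarrow\quad\chi_\ell(x)=\chi_\ell(x').
\tag{$**$}
\]
As $\Cent_\bG(z)$ is connected, the elements of $S$ that are $\bG$-conjugate
to $z$ form a single $S$-class. So $\chi_\ell(D)=1$ and $\chi_\ell(\phi)=p^e$.

\begin{proof}[Proof of Theorem~\ref{ThB} in types $A_{d-1}$ ($d$ odd) and $E_6$]
This includes the twisted groups. Here $D$ is cyclic of odd order and
$\Phi=\langle\phi,\gamma\rangle$ is abelian. The graph automorphism $\gamma$
inverts $D$, and sends each semisimple element to a $\bG$-conjugate of its
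inverse.

We claim that $x\approx x'$ implies that $x$ and $x'$ have the same image in
$\Phi$. Put $(e_1,e_2)=(d,d-1)$ in type $A_{d-1}$ and $(9,12)$ in type $E_6$.
If $S$ is twisted, choose $\ell$ such that $p$ has order $2e_1f$ modulo
$\ell$. Then $e=e_1$ and $\chi_\ell$ is faithful on $\Phi\cong C_{2f}$. If $S$
is untwisted, choose $\ell_1$ such that $q$ has order $e_1$ modulo $\ell_1$.
Then $\chi_{\ell_1}(\gamma)=-1$. If $f>1$, choose also $\ell_2$ such that $p$
has order $e_2f$ modulo $\ell_2$. Then $\chi_{\ell_2}$ has kernel
$\langle\gamma\rangle$ on $\Phi$. These primes exist by Zsigmondy's theorem,
because $S\neq\PSL_3(8)$. The claim now follows from $(**)$.

So $Q$ and $Q'$ have the same image $\bar Q$ in $\Phi$. As $D$ is cyclic, they
also have the same intersection $D_0$ with $D$. They are described, up to
$D$-conjugacy, by two classes in $H^1(\bar Q,D/D_0)$. The largest subgroup of
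odd order in $\bar Q$ is generated by some $\psi$ as above, and restriction to
$\langle\psi\rangle$ is injective on this cohomology group. It therefore
suffices to find elements of $Q\cap D\psi$ and $Q'\cap D\psi$ that are
conjugate in $\Out(S)$.

By the claim, (F1) and Lemma~\ref{shintani}, $\kappa$ takes the value $1$ on
$Q\cap D\psi$ if and only if it does so on $Q'\cap D\psi$. In that case we are
done. Otherwise, if $|D|\leq3$, the non-trivial values of $\kappa$ are
exchanged by $\gamma$, and we are done again. There remains type $A_{d-1}$
with $d\geq5$ and an element $x\in Q\cap D\psi$ with $\kappa(x)\neq1$.

The map $\kappa_0$ factors through the determinant. So
$\kappa(x)=\kappa_0(s)$ for some $s\in\bG^{F_0}$ represented by a semisimple
matrix with eigenvalues $(\zeta,1,\dots,1)$, $\zeta\neq1$. By
Lemma~\ref{shintani}, choose $g\in x$ such that $t:=g^m$ is $\bG$-conjugate to
$s$. Let $h\approx g$, with image $x'\in Q'\cap D\psi$, and put $t'=h^m$. Then
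$t\approx t'$, so $t'$ is semisimple and non-trivial. It is $\bG$-conjugate to
some $s'\in\bG^{F_0}$ with $\kappa_0(s')=\kappa(x')$.

Let $\nu(t)$ be the number of positive roots of $\Cent^\circ_\bG(t)$, so that
$|\Cent_S(t)|_p=q^{\nu(t)}$. We have $|\Cent_G(t)|=|\Cent_H(t')|$ and
$|\Out(S)|_p\leq2f<q^2$. Hence
\[
\nu(t')\geq\nu(t)-1=\binom{d-1}2-1>\binom{d-2}2+1 .
\]
So $t'$ is represented by a matrix with eigenvalues $(\zeta',1,\dots,1)$,
$\zeta'\neq1$.

To compare $\zeta$ and $\zeta'$, let $k=\overline\FF_p$ and let $L$ be the
non-trivial composition factor of the adjoint module of $\bG$. Let $U$ be a
simple $kG$-module lying over the restriction of $L$ to $G\cap\bG^F$. By
Clifford's theorem, the eigenvalues of $t$ on $U$ are $1$ and numbers of the
form $\zeta^{\pm p^j}$, and $1$ does occur. The same is then true for $t'$.

By (F2), $U$ is a simple $kH$-module on which the socle of $H$ acts
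non-trivially. Choose a composition factor $L'$ of its restriction to
$S\langle t'\rangle\leq H$ on which $t'$ has the eigenvalue $1$. Diagonal
automorphisms fix all simple $kS$-modules, so $L'$ is simple and non-trivial
for $S$. By Steinberg's restriction theorem it comes from a simple rational
$\SL_d(k)$-module, and $t'$ acts as a scalar multiple of a lift of $t'$. The
fixed space of $t'$ is a non-zero proper sum of weight spaces, for a maximal
torus containing that lift. So it is not stable under some divided power
$X_\alpha^{(p^i)}$ of a root vector. Then $\alpha(t')^{p^i}$ is an eigenvalue
of $t'$ different from $1$, and it equals $\zeta'^{\pm p^i}$.

It follows that $\zeta'=\zeta^{\pm p^j}$ for some $j$. Thus $s'$ is
$\bG$-conjugate to $a(s)$ for some $a\in\Phi$. Their centralizers are
connected, so they are conjugate in $\bG^{F_0}$. This gives
$\kappa(x')=a(\kappa(x))$, and $x$ and $x'$ are conjugate in $\Out(S)$.
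\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThB} for $S=\POm_8^+(q)$]
Here $\Out(S)=\Sigma\times\langle\phi\rangle$. For odd $p$ we have
$\Sigma=\Sym(4)$ with $D$ its normal four-group. For $p=2$ we have
$\Sigma=\Sym(3)$ and $D=1$. Let $x=\sigma\psi\approx x'=\sigma'\psi'$ in this
decomposition. We show that $\psi=\psi'$ and that $\sigma$ and $\sigma'$ have
the same cycle type.

If $f>1$, choose $\ell$ such that $p$ has order $6f$ modulo $\ell$. Then $e=6$
and $\chi_\ell$ is faithful on $\langle\phi\rangle$. It is trivial on
$\Sigma$, because the graph automorphisms centralize $G_2(q)$, whose order is
divisible by $\ell$. So $\psi=\psi'$ by $(**)$. To compare cycle types we may
pass to powers. So we assume that $x$ and $x'$ are $r$-elements with
$r\in\{2,3\}$, and that $\psi=\phi^{f/m}$.

Let $p$ be odd. The kernel of the action of $\Out(S)$ on
$H^2(S,\FF_2)=\Hom(Z,\FF_2)$ is $D\times\langle\phi\rangle$. By (F2), the
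kernels of $Q$ and $Q'$ on this module correspond. So $\sigma\in D$ if and
only if $\sigma'\in D$. This settles $r=3$. If $\sigma,\sigma'\in D$, then
Lemma~\ref{shintani} and (F1) show that $\sigma=1$ if and only if $\sigma'=1$.
Applying this to $x^2\approx x'^2$ separates transpositions from $4$-cycles.

Let $p=2$. If $m=1$, the order of $x$ gives the cycle type. If $m>1$, then
$F_0=\sigma\phi^{f/m}$ satisfies $F_0^m=F$. By Lemma~\ref{shintani}, the
elements $g\in x$ of order $m$ form one $S$-class, so
$|\Cent_G(g)|=|\bG^{F_0}|\,|\Cent_Q(x)|$. The same applies to $x'$. By (F1),
$\sigma$ and $\sigma'$ give the same value of $|\bG^{F_0}|$. The groups
$D_4(q_0)$, ${}^2D_4(q_0)$ and ${}^3D_4(q_0)$ have distinct orders, so the
cycle types agree.

The class correspondence now yields a bijection $Q\to Q'$ preserving the field
component and the cycle type. A subgroup of $\Sigma$ is determined up to
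conjugacy by the numbers of its elements of each cycle type. So we may assume
that $Q\cap\Sigma=Q'\cap\Sigma=:\Sigma_0$. Let $\psi$ generate the common
image of $Q$ and $Q'$ in $\langle\phi\rangle$. Write
$Q=\langle\Sigma_0,\sigma\psi\rangle$ and
$Q'=\langle\Sigma_0,\sigma'\psi\rangle$. The cosets $\sigma\Sigma_0$ and
$\sigma'\Sigma_0$ contain the same cycle types. This forces them to be
conjugate in $\Norm_\Sigma(\Sigma_0)/\Sigma_0$. Indeed, that is clear if this
group has order at most $2$, or if $\Sigma_0$ is $1$ or $D$. Otherwise
$\Sigma_0$ is generated by a double transposition, and the three non-trivial
cosets consist of transpositions, of double transpositions and of $4$-cycles
respectively. Hence $Q$ and $Q'$ are conjugate, which completes the proof of
Theorem~\ref{ThB}.
\end{proof}

\begin{cor}
A finite primitive permutation group is determined by its integral group ring,
except possibly when its socle is $S^n$ with $n\geq2$ and $S\in\mathcal E$.
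\end{cor}

\begin{proof}
If the socle is abelian, it is a self-centralizing normal $p$-subgroup, and
\cite[Theorem 1.1]{HK} applies. Otherwise it is a direct power of a
non-abelian simple group, and Theorem~\ref{ThA} or Theorem~\ref{ThB} applies.
\end{proof}

\begin{rem}
We do not know whether the restriction on $S$ in Theorem~\ref{ThA} can be
removed for all $n$. The argument of this section combines several primes. For
$n\geq2$, different primes may give different identifications between the
simple factors of $G$ and of $H$, and we have not shown that these agree.
\end{rem}

\end{document}
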